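\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\df}{\,\mathrm d}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title[Independence of neighbouring fractions]{Independence of neighbouring fractions and higher correlations of noncongruence orbits}
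\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the correlations of every order of the orbits in $\Z^2$ of a finite index subgroup of $SL(2,\Z)$. For distinct shifts $h_1,\dots,h_k$, the orbits containing $v+h_1,\dots,v+h_k$ are asymptotically independent once congruence conditions are accounted for. This is the analogue of Chowla's conjecture for these orbits.

We deduce that, for almost all $q$, the modular symbols at $(a+1)/q,\dots,(a+k)/q$ are independent and uniform modulo any $m$ prime to the totient of the level. The lengths of the continued fractions are independent and uniform modulo every $m$. We also find the joint limit laws of these lengths, of Dedekind sums and of other sums over partial quotients.
\end{abstract}

\subjclass[2020]{11F06 (Primary); 11A55, 11B30, 11F67, 37A17 (Secondary)}
\keywords{Noncongruence subgroups, modular symbols, continued fractions, Gowers norms}

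\maketitle

\section{Correlations of noncongruence orbits}

A subgroup $\Gamma$ of finite index in $SL(2,\Z)$ partitions the non-zero column vectors $v=(a,q)\in\Z^2$ into orbits, and each orbit $\cO$ has a positive density $\fd(\cO)$. Let $\overline\Gamma$ be the smallest congruence subgroup containing $\Gamma$, and let $\overline\cO=\overline\Gamma\cO$. Whether $v$ lies in $\overline\cO$ is decided by $\gcd(a,q)$ and a congruence. Whether it lies in $\cO$ depends in general on the whole continued fraction of $a/q$. Such partitions arise in several ways:
\begin{itemize}
\item the orbits of primitive vectors are, up to sign, the cusps of $\Gamma$;
\item modular symbols of weight two, reduced modulo an integer, are constant on the orbits of a suitable $\Gamma$~\cite{Manin,HY};
\item the holonomy vectors of the saddle connections of a square-tiled surface form a finite union of orbits~\cite{Veech}.
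\end{itemize}

We study the following problem. Given orbits $\cO_1,\dots,\cO_k$ and distinct $h_1,\dots,h_k\in\Z^2$, how often do we have
\begin{equation}\label{eq:problem}
v+h_1\in\cO_1,\quad\dots,\quad v+h_k\in\cO_k\ ?
\end{equation}
Chowla's conjecture answers the same question for the two level sets of the Liouville function.

For $k=1$, the problem belongs to the equidistribution theory of closed horocycles~\cite{Sarnak}. For $\Gamma=SL(2,\Z)$ it is a sieve problem about visible lattice points, studied in~\cite{HS,BMP}, and congruence subgroups behave in the same way. For orbits of general lattices, Burrin and Fairchild~\cite{BF} obtained the pair correlation on average. We know of no earlier evaluation of a correlation of order $k\geq3$ outside the congruence case. We solve the problem for all $\Gamma$ and all $k$.

\begin{theorem}\label{th:orbits}
Let $\Gamma$ have finite index in $SL(2,\Z)$, let $\cO_1,\dots,\cO_k$ be non-zero orbits of $\Gamma$ in $\Z^2$, and let $h_1,\dots,h_k\in\Z^2$ be distinct. Let $n(q)$ be the number of $0<a\leq q$ for which $v=(a,q)$ satisfies~\eqref{eq:problem}, and define $\overline n(q)$ similarly with $\overline\cO_i$ in place of $\cO_i$. Then
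$$\sum_{q\leq Q}\Big|n(q)-\overline n(q)\prod_{i=1}^k\frac{\fd(\cO_i)}{\fd(\overline\cO_i)}\Big|=o(Q^2)\qquad(Q\to\infty).$$
\end{theorem}

In other words, around a random point, $\cO$ looks like the set obtained from $\overline\cO$ by keeping each element independently with a fixed probability.

The proof uses compactness and gives no rate of convergence. It also does not remove the average over $q$, which is an open problem already for $k=1$.

\section{Applications}

Throughout this section we fix distinct vectors $h_i=(b_i,c_i)$, $1\leq i\leq k$, and write
$$x_i=\frac{a+b_i}{q+c_i}.$$

\subsection{Modular symbols}

Let $H=H_1(X_0(M),\Z)$. If the denominator of $x\in\Q$ is prime to $M$, the path from $0$ to $x$ defines a class $\{0,x\}\in H$. Mazur and Rubin conjectured that, under suitable hypotheses, the modular symbols of an elliptic curve at the fractions of denominator $q$ equidistribute modulo a prime as $q\to\infty$. This was proved on average over $q$ by Lee and Sun~\cite{LS} and by Constantinescu and Nordentoft~\cite{CN}. For $q$ a large power of a fixed prime, He and Yan~\cite{HY} show that every admissible value occurs. These theorems concern one fraction at a time.

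\begin{theorem}\label{th:symbols}
Let $m$ be prime to $\varphi(M)$, and let $\xi_1,\dots,\xi_k\in H/mH$. Let $A_q$ be the set of $0<a\leq q$ such that $\gcd(q+c_i,(a+b_i)M)=1$ for all $i$. Then
$$\sum_{q\leq Q}\Big|\#\big\{a\in A_q:\ \{0,x_i\}\equiv\xi_i\ (1\leq i\leq k)\big\}-\frac{|A_q|}{|H/mH|^k}\Big|=o(Q^2).$$
\end{theorem}

\subsection{The Euclidean algorithm}

Write $x\in\Q$ as $[a_0;a_1,\dots,a_r]$, with $a_r\geq2$ if $r\geq1$, and put $\ell(x)=r$. The distribution of this length was found by Hensley~\cite{Hensley} and refined by Baladi and Vall\'ee~\cite{BV}. Its equidistribution in residue classes is studied in~\cite{LS}.

\begin{theorem}\label{th:length}
For all $m\geq1$ and all integers $n_1,\dots,n_k$, we have
$$\sum_{q\leq Q}\Big|\#\big\{0<a\leq q:\ \ell(x_i)\equiv n_i\ (\mathrm{mod}\ m)\ (1\leq i\leq k)\big\}-\frac q{m^k}\Big|=o(Q^2).$$
\end{theorem}

\subsection{Joint limit laws}

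At the scale of their fluctuations the lengths $\ell(x_i)$ are not independent, because the fractions $x_i$ share the first half of their expansions. We show that this is the only dependence. For any $f:\Z_{\geq1}\to\R$ and $\epsilon=\pm1$, let
$$S(x)=\sum_{j=1}^{\ell(x)}\epsilon^{j-1}f(a_j).$$

\begin{theorem}\label{th:laws}
Suppose that $B_Q\to\infty$ and that $(S(x)-A_Q)/B_Q$ converges in distribution to a stable law $\nu$, when $x$ is uniform among the rationals of $(0,1]$ of denominator at most $Q$. Let $(a,q)$ be uniform among the pairs with $0<a\leq q\leq Q$. Then
$$\Big(\frac{S(x_i)-A_Q}{B_Q}\Big)_{1\leq i\leq k}\longrightarrow(Y_0+Y_1,\dots,Y_0+Y_k)$$
in distribution, where $Y_0,\dots,Y_k$ are independent and identically distributed, and $Y_0+Y_1$ has law $\nu$.
\end{theorem}

The hypothesis is known in many cases.
\begin{itemize}
\item For $S=\ell$ it is Hensley's theorem. The limit is a Gaussian vector in which any two coordinates have correlation $\frac12$.
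\item The Dedekind sum satisfies $s(x)=\frac1{12}\sum(-1)^{j-1}a_j+O(1)$~\cite{Hickerson}. By Vardi's theorem~\cite{Vardi}, the conclusion holds for $s(x_i)/\log Q$, with Cauchy variables $Y_i$ of scale $1/(4\pi)$.
\item For $S(x)=\sum a_j^\lambda$ with $\lambda\geq0$, the stable limit law is due to Bettin and Drappeau~\cite[\S9.3]{BD}.
\end{itemize}
Kim and Lee~\cite{KL} have recently proved that the two halves of a single fraction are asymptotically independent, even for a fixed denominator. Theorem~\ref{th:laws} requires the joint independence of $k+1$ halves.

\section{Overview}

\subsection{Reduction to Gowers uniformity}

Let $T=\smat{1&1\\0&1}$ and $e_1=(1,0)$. Suppose for simplicity that $\alpha$ is a $\Gamma$-invariant function with mean zero on each residue class. We estimate $\sum_v\prod_i\alpha(v+h_i)$, over $|v|\ll Q$, in three steps.

First, a shear $T^n\in\Gamma$ moves each $h_i$ horizontally, at a speed equal to its height, and it almost preserves long thin triangles. We may therefore average over $n$. Van der Corput's inequality then leaves only horizontal shifts. Fr\k{a}czyk and Machado~\cite{FM} similarly combine linear symmetries with multiple ergodic averages to classify $ASL(d,\Z)$-invariant random subsets of $\Z^d$ for $d\geq3$. Trading fixed shifts for averaged ones is also the plan of Tao's work on the logarithmic Chowla conjecture~\cite{TaoChowla}.

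Second, we reduce the matrix with columns $e_1,v$. It equals $\delta\,(w\ u)$ with $\delta\in SL(2,\Z)$ and $u,w$ of size about $\sqrt Q$, so that
\begin{equation}\label{eq:dual}
v+je_1=\delta(u+jw).
\end{equation}
This is Heilbronn's device of cutting a continued fraction in two~\cite{Heilbronn}. It turns consecutive points at scale $Q$ into arithmetic progressions at scale $\sqrt Q$, with both parameters free. Averages over such progressions are controlled by Gowers norms.

Third, we show that these norms are small. By the inverse theorem of Green, Tao and Ziegler, we have to rule out a correlation with a nilsequence. Such a correlation would produce a non-constant invariant function for an action of a finite index subgroup on the product of $\R^2$ and a nilmanifold, and we prove that this action is ergodic.

\subsection{Statement of the main correlation estimate}\label{sec:main}

From now until the end of Section~\ref{sec:proof}, $\Gamma$ is normal. We put $G=SL(2,\Z)/\Gamma$, and denote by $W$ the order of $T$ in $G$. Let $\cC$ be the quotient of $G\times\R$ by the relations $(g,\theta)\sim(gT^n,\theta+n)$, $n\in\Z$. It is a disjoint union of circles of length $W$, one for each orbit of primitive vectors. The group $G$ acts on the left by isometries, and we give $\cC$ its uniform probability measure.

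For a primitive $v$, choose $\gamma=(v\ v')\in SL(2,\Z)$. The \emph{label}
$$\lambda(v)=\big(\gamma\Gamma,\ \langle v,v'\rangle/|v|^2\big)\in\cC$$
does not depend on $v'$. We write $\theta(v)\in\R/\Z$ for its second coordinate, and set $\lambda(dv)=\lambda(v)$ for $d\geq1$. For $v=(a,q)$ we call $a/q$ the slope of $v$, and write $\ell(v)=\ell(a/q)$, with $\ell(\infty)=0$.

A family $\alpha=\alpha_Q$ of functions on $\Z^2$ is \emph{admissible} if
\begin{equation}\label{eq:admissible}
\alpha(v)=\1_{\gcd(v)=d}\ \e(t\ell(v))\,\Phi(\lambda(v)).
\end{equation}
Here $d\geq1$ and $t\in\R$ are fixed, with either $t=0$ or $2t\notin\Z$. The function $\Phi:\cC\to\C$ may depend on $Q$, is bounded by $1$, and has total variation $\Var(\Phi)=o(Q)$.

Let $\Phi^\sharp$ be the function obtained by replacing $\Phi$ by its mean on each $\overline\Gamma$-orbit of circles. If $t=0$, define $\alpha^\sharp$ by~\eqref{eq:admissible} with $\Phi^\sharp$ in place of $\Phi$. If $2t\notin\Z$, put $\alpha^\sharp=0$. We call $\alpha$ \emph{balanced} if $\alpha^\sharp=0$.

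\begin{theorem}\label{th:main}
Let $\alpha_1,\dots,\alpha_k$ be admissible, let $h_1,\dots,h_k\in\Z^2$ be distinct, and let $\Omega\subset\R^2$ be bounded and Jordan measurable. Let $\beta=\beta_Q:\Z^2\to\C$ be bounded by $1$, with
$$\sum_{|v|\leq KQ}|\beta(v+e_1)-\beta(v)|=o(Q^2)\qquad\text{for every fixed }K.$$
Then
$$\sum_{v\in Q\Omega}\beta(v)\prod_{i=1}^k\alpha_i(v+h_i)=\sum_{v\in Q\Omega}\beta(v)\prod_{i=1}^k\alpha_i^\sharp(v+h_i)+o(Q^2).$$
\end{theorem}

For $\gamma\in SL(2,\Z)$, let $\alpha^\gamma$ be given by~\eqref{eq:admissible} with $\Phi(\gamma\,\cdot)$ in place of $\Phi$. It depends only on $\gamma\Gamma$. The functions $\overline\alpha$ and $\alpha^\gamma$ are admissible, and since $\overline\Gamma$ is normal they are balanced whenever $\alpha$ is. As $\alpha(-v)=\alpha^{-I}(v)$, it will suffice to treat domains in the upper half-plane.

\subsection*{Notations}

We write $\e(x)=\exp(2\pi ix)$, and $\E$ for an average over a finite set. The area of $\Omega$ is $|\Omega|$, and $\|\delta\|$ is the operator norm. A box is a product of two bounded intervals. The symbol $o(\cdot)$ refers to $Q\to\infty$, all other parameters being fixed. If $F_R$ are uniformly bounded functions on $\Z^2$, the measures giving mass $R^{-2}F_R(v)$ to $v/R$ converge along a subsequence to $\psi(z)\df z$, with $\psi$ bounded. We call $\psi$ a \emph{weak limit of $F_R$ at scale $R$}.

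\section{Lemmas}

\subsection{Labels}

Let $v=(a,q)$ be primitive, and put $v^\perp=(-q,a)$. With $v'$ as above, we have $v'=\theta v+v^\perp/|v|^2$, where $\theta=\langle v,v'\rangle/|v|^2$. Taking second coordinates gives
\begin{equation}\label{eq:theta}
\theta(v)\equiv\frac{\overline a}q-\frac a{q|v|^2}\pmod1,\qquad a\overline a\equiv1\ (\mathrm{mod}\ q).
\end{equation}
Applying $\delta\in SL(2,\Z)$ to the same identity and pairing with $\delta v$ gives
\begin{equation}\label{eq:label}
\dist\big(\lambda(\delta v),\delta\lambda(v)\big)\leq\frac{\|\delta\|}{|v|\,|\delta v|}.
\end{equation}

\begin{lemma}\label{lem:osc}
Fix $C,K\geq1$, and let $\osc(v)$ be the oscillation of $\Phi$ on the ball of centre $\lambda(v)$ and radius $C/Q$. If $\Var(\Phi)=o(Q)$ and $R\geq\sqrt Q$, then the sum of $\osc(v)$ over the primitive $v$ with $R/K\leq|v|\leq KR$ is $o(R^2)$.
\end{lemma}

\begin{proof}
We claim that an arc of length $O(1/Q)$ contains the labels of $O(R^2/Q)$ such vectors. A quarter turn preserves $\theta$, so we may assume $|a|\leq|q|$. By~\eqref{eq:theta}, $\theta(v)$ is within $O(R^{-2})$ of $\overline a/q$. This fraction determines $v$ up to $O(1)$ choices, and distinct such fractions are $(KR)^{-2}$-separated, which proves the claim.

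Now cover $\cC$ by arcs of length $O(1/Q)$, with bounded overlap, so that each of our balls lies in one of them. The sum is then $O(R^2\Var(\Phi)/Q)$.
\end{proof}

\subsection{Continued fractions}

To a word $(a_0;a_1,\dots,a_n)$ with convergents $p_j/q_j$ we attach the matrix $\eta=\smat{p_n&p_{n-1}\\q_n&q_{n-1}}$ and the cylinder $\eta((1,\infty))$. We have $\det\eta=1$ for odd $n$, and
\begin{equation}\label{eq:word}
\ell(\eta x)=\ell(x)+n+1\qquad(x\in\Q,\ x>1).
\end{equation}
Call the cylinder \emph{$\eps$-fine} if $n\geq1$, $a_n\geq2$ and $q_nq_{n-1}>1/\eps$. Its length is then less than $\eps$. The maximal $\eps$-fine cylinders are disjoint and cover almost all of $\R$.

\begin{lemma}\label{lem:serret}
Let $\delta\in SL(2,\Z)$. The function $\ell(\delta x)-\ell(x)$ is constant on the rationals of any $\eps$-fine cylinder at distance at least $\eps$ from $\delta^{-1}\infty$.
\end{lemma}

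\begin{proof}
Let $(c,c')$ be the bottom row of $\delta$, and let $r_j=p_j/q_j$. The bottom row of $\delta\eta$ is $\big(q_n(cr_n+c'),\,q_{n-1}(cr_{n-1}+c')\big)$. Since $r_n$ is an endpoint of the cylinder and $|r_n-r_{n-1}|<\eps$, the ratio $(cr_{n-1}+c')/(cr_n+c')$ lies in $(0,2)$. As $q_n\geq2q_{n-1}$, that row is $\pm(A,B)$ with $A>B>0$. By~\cite[Theorem~172]{HW}, $\pm\delta\eta$ is the matrix of a word, and we apply~\eqref{eq:word} twice.
\end{proof}

Hence, for fixed $\gamma\in SL(2,\Z)$, the function $\e\big(t(\ell(\gamma v)-\ell(v))\big)$ extends to a locally constant function $c(\gamma,z)$ on an open cone of full measure in $\R^2$. It is homogeneous of degree $0$, and $c(\gamma\gamma',z)=c(\gamma,\gamma'z)c(\gamma',z)$ almost everywhere. By~\eqref{eq:label} and Lemma~\ref{lem:osc}, every admissible $\alpha$ satisfies
\begin{equation}\label{eq:equiv}
\sum_{|v|\leq KR}\big|\alpha(\gamma v)-c(\gamma,v)\alpha^\gamma(v)\big|=o(R^2)\qquad(R\geq\sqrt Q),
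\end{equation}
where we put $c(\gamma,v)=1$ outside the cone.

\subsection{Ergodicity}

\begin{lemma}\label{lem:ergodic}
Let $\rho$ be a smooth action of $SL(2,\R)$ by automorphisms on a connected, simply connected nilpotent Lie group $N$. Assume that $N/[N,N]$ has no trivial summand. Let $X$ be a compact homogeneous space of $N$, with its invariant probability measure. Let a finite index subgroup $\Gamma_1\subset SL(2,\Z)$ act on $X$, preserving the measure, with $\gamma(nx)=(\rho(\gamma)n)\gamma x$. Then $\Gamma_1$ acts ergodically on $\R^2\times X$.
\end{lemma}

\begin{proof}
The group $N\rtimes SL(2,\R)$ acts transitively on $\Gamma_1\backslash(SL(2,\R)\times X)$, preserving a finite measure, by
$$h(g,x)=(gh^{-1},x),\qquad n(g,x)=\big(g,(\rho(g)n)x\big).$$
If $F$ is bounded and $\Gamma_1$-invariant on $\R^2\times X$, then $F(ge_1,x)$ is a function on this quotient which is fixed by the upper unipotent group. By Moore's theorem~\cite{Moore}, it is fixed by $SL(2,\R)$. By Mautner's lemma, it is fixed by every element of $N$ which is contracted by a diagonal matrix.

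The Lie algebra of its stabilizer in $N$ is thus an invariant subalgebra containing every non-trivial irreducible summand. It maps onto the abelianization, so it is the whole Lie algebra. Therefore $F$ is constant.
\end{proof}

When $X$ is a point, this is the classical ergodicity of $\Gamma_1$ on $\R^2$.

\subsection{Gowers norms and nilsequences}

In this subsection, $K$ is fixed and all functions $F,F_i$ on $\Z^2$ are bounded by $1$ and supported in $[-KR,KR]^2$. With $\Delta_nF(v)=F(v+n)\overline{F(v)}$, put
$$\|F\|_{U^s}^{2^s}=R^{-2(s+1)}\sum_{v,n_1,\dots,n_s\in\Z^2}\Delta_{n_1}\cdots\Delta_{n_s}F(v).$$
We quote three results, in the terminology of~\cite{GT}. The first is the generalized von Neumann inequality~\cite[\S1.3]{TaoBook}, applied in $(\Z/p\Z)^2$ for a prime $p\asymp R$ large enough to avoid wrapping around.

\begin{lemma}\label{lem:vN}
If $k\geq1$ and $j_0,\dots,j_k$ are distinct integers, then
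$$\sum_{w\in\Z^2}\Big|\sum_{u\in\Z^2}\prod_{i=0}^kF_i(u+j_iw)\Big|\ll_{K,j_0,\dots,j_k}R^4\|F_1\|_{U^{k+1}}.$$
\end{lemma}

\begin{lemma}[Green--Tao--Ziegler]\label{lem:inverse}
Suppose that $s\geq1$ and $\|F_R\|_{U^{s+1}}\gg1$ along a sequence $R\to\infty$. Then there are a filtered nilmanifold $N/\Lambda$ of degree at most $s$, a continuous function $\Psi$ on it, and polynomial sequences $g_R:\Z^2\to N$, such that along a subsequence
$$\Big|\sum_vF_R(v)\Psi(g_R(v)\Lambda)\Big|\gg R^2.$$
\end{lemma}

This is~\cite[Theorem~1.3]{GTZ}, transferred by the map $(a,q)\mapsto a+\lceil5KR\rceil q$, which is a Freiman isomorphism on the support. The theorem provides finitely many nilmanifolds and uniformly Lipschitz functions, so both may be fixed along a subsequence.

\begin{lemma}[Green--Tao]\label{lem:factor}
Let $N/\Lambda$ be a filtered nilmanifold of degree at most $s$, and let $g_R:\Z^2\to N$ be polynomial sequences, with $R\to\infty$. There are a connected rational subgroup $N'$, an integer $D$ and rational elements $\kappa_r\in N$ such that, along a subsequence,
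$$g_R(v)\Lambda=\sigma_R(v/R)\,g'_R(v)\,\kappa_r\Lambda\qquad(v\equiv r\ (\mathrm{mod}\ D)),$$
with the following properties.
\begin{enumerate}
\item The maps $\sigma_R:\R^2\to N$ converge locally uniformly to a continuous map $\sigma$.
\item The $g'_R$ are polynomial sequences in $N'$ of degree at most $s$. For every class $r$ and every box $\Omega$ of positive area, the points $g'_R(v)\kappa_r\Lambda$ with $v\in R\Omega$ and $v\equiv r$ equidistribute in the compact orbit $N'\kappa_r\Lambda/\Lambda$.
\end{enumerate}
\end{lemma}

This is the limiting form of the factorization theorem~\cite[Theorem~10.2]{GT} for a square; see also~\cite[Appendix~D]{GTZ}. One applies that theorem repeatedly, passing to subsequences, until $\dim N'$ no longer drops. By~\cite[Theorem~8.6]{GT}, total equidistribution of $g'_R$ is a condition on the coefficients of its horizontal characters. This condition is unaffected by a change of box or progression, or by passing to a commensurable lattice, which gives (2) as stated.

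\section{Mean values}

In this section and the next two, $R=\sqrt Q$.

\begin{lemma}\label{lem:mean}
Let $\alpha$ be admissible with $d=1$, and let $\Omega$ be a box. Then
$$R^{-2}\sum_{v\in R\Omega}\alpha(v)=\1_{t=0}\,\frac{|\Omega|}{\zeta(2)}\int_\cC\Phi+o(1).$$
\end{lemma}

\begin{proof}
We pass to a subsequence along which $\int\Phi$ converges and each $\alpha^g$ has a weak limit $\psi_g$ at scale $R$. Write $\psi=\psi_I$. By~\eqref{eq:equiv},
\begin{equation}\label{eq:psi}
\psi(gz)=c(g,z)\psi_g(z),\qquad\psi_g(\gamma z)=c(\gamma,z)\psi_g(z)\qquad(g\in SL(2,\Z),\ \gamma\in\Gamma).
\end{equation}

\emph{The case $t=0$.} By ergodicity, all the $\psi_g$ equal one constant $\psi$. To compute it, we may replace $\Phi$ by its average over $G$, which is a function of $\theta\in\R/\Z$.

Let $\mathcal T=\{0<x,y\leq1<x+y\}$. If $v=(a,q)\in R\mathcal T$ is primitive and $v'=(a',q')$, then $a'/a<q'/q$ are consecutive Farey fractions of order $\lfloor R\rfloor$. The interval between them has length $1/(aq)$ and contains $\theta(v)$, and these intervals tile $\R/\Z$. Those with $\min(a,q)<R/K$ have total length $O(1/K)$, and to the others we apply Lemma~\ref{lem:osc}. Thus
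$$\lim\int\Phi=\lim\sum_{v\in R\mathcal T}\frac{\alpha(v)}{aq}=\psi\int_{\mathcal T}\frac{\df x\df y}{xy}=\zeta(2)\psi.$$

\emph{The case $2t\notin\Z$.} Suppose that $\psi\neq0$. For every $y>0$, the function $\psi(yz)\overline{\psi(z)}$ is $\Gamma$-invariant, hence constant. So $|\psi|$ is constant, and $\psi(yz)=y^{i\tau}\psi(z)$ for some real $\tau$. After a change on a null set, this homogeneity holds everywhere, for $\psi$ and for each $\psi_g$.

We now argue as in the proof of Liv\v sic's regularity theorem. Let $\phi(x)=\psi(x,1)$. Almost every $x_0$ is a Lebesgue point of $\phi$ and has $a_n(x_0)\to\infty$ along a sequence of odd $n$. Let $\eta_n$ be the matrix of the word $(a_0;a_1,\dots,a_n)$ of such an $x_0$. We may assume that all the $\eta_n$ lie in one coset $g\Gamma$. By~\eqref{eq:word} and~\eqref{eq:psi}, for almost all $y\in(0,1)$,
$$\e(t(n+1))\,\psi_g(1,y)=(q_n+q_{n-1}y)^{i\tau}\,\phi\Big(\frac{p_n+p_{n-1}y}{q_n+q_{n-1}y}\Big).$$
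The last factor tends to $\phi(x_0)$ in $L^1(0,1)$, and $q_{n-1}/q_n\to0$. Hence $\psi_g(1,y)$ is a non-zero constant on $(0,1)$.

Finally, the matrix $\gamma=\smat{1&W\\0&1}\smat{1&0\\W&1}$ of the word $(W;W)$ lies in $\Gamma$. It maps $(1,y)$ to $(W^2+1+Wy,\,W+y)$, so~\eqref{eq:psi} gives
$$(W^2+1+Wy)^{i\tau}=\e(2t)$$
for almost all $y\in(0,1)$. This forces $\tau=0$ and $2t\in\Z$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:balanced}
If $\alpha$ is balanced, then for every box $\Omega$ and every class $r$ modulo $D$,
$$\sum_{v\in R\Omega,\ v\equiv r}\alpha(v)=o(R^2).$$
\end{lemma}

\begin{proof}
Dividing $v$ by $d$ and refining the classes, we may assume that $d=1$ and $\overline\Gamma=\Gamma\,\Gamma(D)$. The function $\alpha\1_{v\equiv r}$ is admissible for $\Gamma\cap\Gamma(D)$, so Lemma~\ref{lem:mean} settles the case $2t\notin\Z$.

Let $t=0$. The group $\Gamma(D)$ is transitive on the primitive vectors of the class $r$. The uniform measure on the corresponding circles for $\Gamma\cap\Gamma(D)$ therefore projects to the uniform measure on one $\overline\Gamma$-orbit of circles of $\cC$. The mean of $\Phi$ there is zero, and Lemma~\ref{lem:mean} applies again.
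\end{proof}

\section{Gowers uniformity}

\begin{proposition}\label{prop:gowers}
If $\alpha$ is balanced, then $\|\alpha\1_{R\Omega}\|_{U^{s+1}}=o(1)$ for every box $\Omega$ and every $s\geq1$.
\end{proposition}

By Lemma~\ref{lem:inverse}, it suffices to prove that any sequence of values of $R$ has a subsequence along which
\begin{equation}\label{eq:nilgoal}
\sum_{v\in R\Omega}\alpha(v)\Psi(g_R(v)\Lambda)=o(R^2).
\end{equation}

\subsection{An equivariant nilsequence}

Let $(N_j)$ be the filtration of $N$. Let $\widetilde N$ be the group of polynomial maps $p:M_2(\Z)\to N$ adapted to it, and let $\widetilde\Lambda$ be the subgroup of those with values in $\Lambda$. By Taylor expansion~\cite[\S\S6, 8]{GT}, $\widetilde N/\widetilde\Lambda$ is a nilmanifold. It is filtered by the subgroups of maps with values in $N_j$.

Each $p$ extends to a polynomial map on $M_2(\R)$. The formula $(\rho(\gamma)p)(A)=p(A\gamma)$ therefore defines an algebraic action of $SL(2,\R)$ by automorphisms of $\widetilde N$, and $\rho(SL(2,\Z))$ preserves $\widetilde\Lambda$. The sequence $\widetilde g_R(v):A\mapsto g_R(Av)$ is polynomial in $v$, and evaluation at $A=I$ gives back $g_R(v)$. Dropping the tildes, we may thus assume that $\rho$ acts on $N$ and that
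\begin{equation}\label{eq:gequiv}
g_R(\gamma v)=\rho(\gamma)g_R(v)\qquad(\gamma\in SL(2,\Z)).
\end{equation}

Apply Lemma~\ref{lem:factor}, fix a class $r$ modulo $D$, and put $\Gamma_1=\Gamma\cap\Gamma(D)$. Give mass $D^2/R^2$ to each point
$$\big(v/R,\ g_R(v)\Lambda\big)\in\R^2\times N/\Lambda,\qquad v\equiv r.$$
These measures converge vaguely to a measure $\mu$ with Lebesgue marginal on $\R^2$. Its fibre $\mu_z$ is the translate by $\sigma(z)$ of the Haar measure of $N'\kappa_r\Lambda/\Lambda$. By~\eqref{eq:gequiv}, $\mu$ is $\Gamma_1$-invariant. Since $\mu_z$ is continuous in $z$, we get
\begin{equation}\label{eq:fibres}
\rho(\gamma)_*\mu_z=\mu_{\gamma z}\qquad(\gamma\in\Gamma_1)
\end{equation}
for every $z$, including $z=0$.

If we multiply the masses by $\alpha(v)$, the measures converge along a subsequence to $\psi\mu$, with $\psi$ bounded. By~\eqref{eq:equiv} and Lemma~\ref{lem:balanced}, we have almost everywhere
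\begin{equation}\label{eq:eigen}
\psi(\gamma z,\rho(\gamma)x)=c(\gamma,z)\psi(z,x)\quad(\gamma\in\Gamma_1),\qquad\int\psi(z,x)\df\mu_z(x)=0.
\end{equation}
We will show that $\psi=0$. Summing over $r$ then gives~\eqref{eq:nilgoal}.

\subsection{Straightening the fibres}

The support $X$ of $\mu_0$ is a compact orbit of the group $N_*=\sigma(0)N'\sigma(0)^{-1}$. The stabilizer of $X$ in $N$ is a closed subgroup made of countably many cosets of $N_*$, so its identity component is $N_*$. By~\eqref{eq:fibres} at $z=0$, the group $\rho(\Gamma_1)$ preserves $X$, and hence $N_*$. By Zariski density, $\rho(SL(2,\R))$ preserves $N_*$.

Put $\omega(z)=\sigma(z)\sigma(0)^{-1}$, so that $\mu_z=\omega(z)_*\mu_0$. For $\gamma\in\Gamma_1$, the element
$$\varkappa_\gamma(z)=\omega(\gamma z)^{-1}\rho(\gamma)\omega(z)$$
stabilizes $X$, by~\eqref{eq:fibres}. It is continuous in $z$ and trivial at $z=0$, so it lies in $N_*$. This means that the map $z\mapsto\omega(z)N_*$ is $\Gamma_1$-equivariant.

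The projection $N\to N/N_*$ has a continuous equivariant section. Indeed, let $(\mathfrak c_j)$ be the lower central series of the Lie algebra of $N$, and let $\mathfrak n_*$ be the Lie algebra of $N_*$. Choose an $SL(2,\R)$-invariant complement $\mathfrak m_j$ to $(\mathfrak c_j\cap\mathfrak n_*)+\mathfrak c_{j+1}$ in $\mathfrak c_j$. Every coset of $N_*$ then has a unique representative $\exp(Z_1)\exp(Z_2)\cdots$ with $Z_j\in\mathfrak m_j$.

Let $\omega'(z)$ be the representative of $\omega(z)N_*$. The map $(z,x)\mapsto(z,\omega'(z)^{-1}x)$ commutes with $\Gamma_1$, and it carries $\mu$ to the product measure $\mathrm dz\otimes\mu_0$ on $\R^2\times X$.

\subsection{Absence of invariant characters}

\begin{lemma}\label{lem:notrivial}
The representation $N_*/[N_*,N_*]$ of $SL(2,\R)$ has no trivial summand.
\end{lemma}

\begin{proof}
Suppose that it has one. The group $\Gamma_1$ acts by affine maps on the torus $[N_*,N_*]\backslash X$, so the non-zero space of invariant linear forms is rational. We obtain a non-zero homomorphism $\chi_0:N_*\to\R$ and a continuous map $\chi:X\to\R/\Z$ such that $\chi(nx)=\chi_0(n)+\chi(x)$, and such that $\chi\circ\rho(\gamma)-\chi$ is constant for each $\gamma\in\Gamma_1$.

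For $v\equiv r$, let $x_R(v)=\sigma(0)g'_R(v)\kappa_r\Lambda\in X$. Then $\chi(x_R(v))\equiv P_R(v)\pmod1$ for a real polynomial $P_R$ of degree at most $s$. By~\eqref{eq:gequiv} and Lemma~\ref{lem:factor}(1), the distance between $x_R(\gamma v)$ and $\varkappa_\gamma(v/R)\rho(\gamma)x_R(v)$ tends to $0$, uniformly for $|v|\leq R$. Hence, for $v\equiv r$ in this range,
\begin{equation}\label{eq:phase}
\e\big(P_R(\gamma v)-P_R(v)\big)=\phi_\gamma(v/R)+o(1),
\end{equation}
where $\phi_\gamma$ is continuous and of modulus $1$.

The spaces of binary forms of degrees $0,\dots,s$ are absolutely irreducible and pairwise non-isomorphic under $\Gamma_1$. By the density theorem, the projection $P\mapsto P-P(0)$ is given by an element of $\Q[\Gamma_1]$. Its coefficients sum to zero, since it kills the constants. So there are $\gamma_j\in\Gamma_1$ and integers $n_j$ and $n\neq0$ such that
$$\sum_jn_j(P\circ\gamma_j-P)=n(P-P(0))\qquad(\deg P\leq s).$$
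By~\eqref{eq:phase}, $\e(nP_R(v)-nP_R(0))$ is then uniformly close to a fixed continuous function of $v/R$. On a small box, this contradicts the equidistribution of $x_R(v)$ in $X$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gowers}}

View $\psi$ as a function on $\R^2\times X$. By~\eqref{eq:eigen}, the function $\psi(z,x)\overline{\psi(z,x')}$ is $\Gamma_1$-invariant on $\R^2\times X\times X$. By Lemma~\ref{lem:notrivial}, we may apply Lemma~\ref{lem:ergodic} to $N_*\times N_*$, so this function is constant. Its integral over $(x,x')$ vanishes, again by~\eqref{eq:eigen}. Hence $\psi=0$.\qed

\section{Horizontal correlations}

\begin{proposition}\label{prop:row}
Let $\alpha_1,\dots,\alpha_k$ be admissible, with $\alpha_1$ balanced, and let $j_1,\dots,j_k$ be distinct integers. For every bounded Jordan measurable set $\Omega$,
$$\sum_{v\in Q\Omega}\prod_{i=1}^k\alpha_i(v+j_ie_1)=o(Q^2).$$
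\end{proposition}

\begin{proof}
We may assume that $\Omega$ is a closed box in the open upper half-plane, so that $q\asymp Q$. After a translation, we may also assume that all the $j_i$ are positive.

\emph{Reduction.} Let $\mathcal F$ be a semi-algebraic fundamental domain for the left action of $SL(2,\Z)$ on real matrices of positive determinant, consisting of matrices whose rows form a reduced basis. For each $v=(a,q)\in Q\Omega$, there is a unique factorization
$$(e_1\ v)=\delta\,(w\ u),\qquad\delta\in SL(2,\Z),\quad(w\ u)\in\mathcal F.$$
The rows of $(w\ u)$ span the lattice $\{(m,n):n\equiv am\ (\mathrm{mod}\ q)\}$, of covolume $q$.

Let $K$ be large. If $\|(w\ u)\|>KR$, this lattice contains a vector with $1\leq m\ll R/K$ and $|n|\ll R/K$. For given $q$ and $m$, this leaves $O(R/K+\gcd(m,q))=O(R/K)$ classes $a$ modulo $q$. These $v$ therefore contribute $O(Q^2/K^2)$. By~\eqref{eq:dual}, the others contribute
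\begin{equation}\label{eq:rowsum}
\sum_{\delta}\ \sum_{u\in D_\delta\cap\Z^2}\ \prod_{i=1}^k\alpha_i\big(\delta(u+j_iw)\big),\qquad w=\delta^{-1}e_1,
\end{equation}
where
$$D_\delta=\big\{u\in\R^2:\ (w\ u)\in\mathcal F,\ \|(w\ u)\|\leq KR,\ \delta u\in Q\Omega\big\}.$$
The sets $D_\delta$ are semi-algebraic, of bounded complexity.

From now on, implied constants may depend on $K$. Let $u\in D_\delta$ and $u_i=u+j_iw$. From $\det(w\ u_i)\asymp R^2$ and $\delta=(e_1\ \delta u)(w\ u)^{-1}$, we get
\begin{equation}\label{eq:sizes}
|w|\asymp|u_i|\asymp R,\qquad\|\delta\|\ll R,\qquad|\delta u_i|\asymp Q.
\end{equation}
The vector $w$ determines $\delta$ up to a left factor $T^n$, and the bottom row of $\delta$ has length $|w|$. So each $w$ arises from $O(1)$ matrices $\delta$, and~\eqref{eq:rowsum} involves $O(R^2)$ matrices.

\emph{The labels.} By~\eqref{eq:label} and~\eqref{eq:sizes}, whenever $u_i$ has the gcd prescribed by $\alpha_i$, the distance from $\lambda(\delta u_i)$ to $\delta\lambda(u_i)$ is $O(1/Q)$. By Lemma~\ref{lem:osc}, we may replace $\alpha_i(\delta u_i)$ by
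\begin{equation}\label{eq:replace}
\e\big(t_i(\ell(\delta u_i)-\ell(u_i))\big)\,\alpha_i^\delta(u_i)
\end{equation}
at a cost $o(R^2)$ for each $\delta$. This is uniform in $\delta$, because $G$ is finite.

\emph{The lengths.} The slope of $w$ is $\delta^{-1}\infty$. Since $\det(w\ u_i)\asymp R^2$, it differs from the slope of $u_i$ by at least $2\eps$, for some $\eps=\eps(K)>0$. By Lemma~\ref{lem:serret}, for a given $\delta$ the first factor of~\eqref{eq:replace} is constant as long as the slope of $u_i$ stays in one $\eps$-fine cylinder.

Let $\eps'>0$. Choose a finite family of disjoint $\eps$-fine cylinders, and cut $[-KR,KR]^2$ into a bounded number of equal squares $B$. For each $\delta$, discard the squares which meet the boundary of $D_\delta$. Discard also those for which, for some $i$, the slopes of the points of $B+j_iw$ do not all lie in a single cylinder of the family. If the family is large enough and the grid is fine enough, the discarded squares contain at most $\eps'R^2$ lattice points, uniformly in $\delta$.

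Each remaining square is either disjoint from $D_\delta$ or contained in it. In the second case the first factor of~\eqref{eq:replace} is constant on it. Therefore~\eqref{eq:rowsum} is
$$\ll\sum_{g\in G}\sum_B\sum_{|w|\leq KR}\Big|\sum_u\1_B(u)\prod_{i=1}^k\alpha_i^g(u+j_iw)\Big|+\eps'R^4+o(R^4).$$
Here the $\alpha_i^g$ may be truncated to a box of size $O(R)$. By Lemma~\ref{lem:vN} with $j_0=0$, and by Proposition~\ref{prop:gowers} applied to $\alpha_1^g$, the first term is $o(R^4)=o(Q^2)$. We conclude by letting $\eps'\to0$ and then $K\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

The functions $\alpha_i^\sharp$ are admissible, and the functions $\frac12(\alpha_i-\alpha_i^\sharp)$ are balanced. By telescoping, we may assume that $\alpha_1$ is balanced. We then have to show that $\sum_{v\in Q\Omega}\beta(v)F(v)=o(Q^2)$, where
$$F(v)=\prod_{i=1}^k\alpha_i(v+h_i).$$

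\subsection{Thin triangles}

For $A\geq2$ and $b>0$, let $\mathcal T_{A,b}=\{(x,y):0<Ay\leq x\leq b\}$.

\begin{lemma}\label{lem:thin}
Suppose that the second coordinates $c_i$ of the $h_i$ are distinct. Then, for every integer $J\geq1$,
$$\limsup_{Q\to\infty}\big|\E_{v\in Q\mathcal T_{A,b}}F(v)\big|\ll_k\frac{WJ^2}A+J^{-2^{1-k}}.$$
\end{lemma}

\begin{proof}
Write $\langle\cdot\rangle$ for the average over $Q\mathcal T_{A,b}$, and let $U$ be the translation by $We_1$. The average is invariant, up to $o(1)$, under any fixed translation. Put $F_i(v)=\alpha_i(v+h_i)$.

For $n\leq J^2$, we have $T^{Wn}\in\Gamma$ and $c(T^{Wn},\cdot)=1$. The symmetric difference of $\mathcal T_{A,b}$ and $T^{Wn}\mathcal T_{A,b}$ has area at most $(2Wn/A)|\mathcal T_{A,b}|$. Since $T^{Wn}h_i=h_i+Wnc_ie_1$, the estimate~\eqref{eq:equiv} at scale $Q$ gives
$$\langle F\rangle=\E_{n\leq J^2}\Big\langle\prod_{i\leq k}U^{c_in}F_i\Big\rangle+O(WJ^2/A)+o(1).$$
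Translate by $U^{-c_kn}$, remove $F_k$ by the Cauchy--Schwarz inequality, and apply van der Corput's inequality in $n$. The squared modulus of the main term is then at most
$$\E_{l,l'\leq J}\Big|\E_{n\leq J^2}\Big\langle\prod_{i<k}U^{c_in}\big(U^{(c_i-c_k)l}F_i\cdot\overline{U^{(c_i-c_k)l'}F_i}\big)\Big\rangle\Big|+O(1/J)+o(1).$$

After $k-1$ such steps, we are left with averages of a product of $2^{k-1}$ translates of $F_1$ and $\overline{F_1}$. The exponents of $U$ are the numbers $\sum_{i\geq2}(c_1-c_i)l_i^*$, with $l_i^*\in\{l_i,l_i'\}$. Since $c_1\neq c_i$, they are distinct for all but a proportion $O_k(1/J)$ of the parameters. When they are distinct, the average is $o(1)$ by Proposition~\ref{prop:row}.
\end{proof}

\subsection{General domains}

Let $\psi$ be a weak limit of $F$ at scale $Q$. We show that $\psi=0$ on the upper half-plane.

Fix an integer $A\geq2$, and let $n_0$ be so large that every continued fraction has $q_{n_0}>\max|h_i-h_j|$. For almost every real $x$, there is a least odd $n\geq n_0$ with $a_{n+1}(x)\geq A$. This partitions almost all of $\R$ into intervals $I=\eta([A,\infty))$ of length at most $1/A$, where $\eta\in SL(2,\Z)$ is the matrix of a word.

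For such an $\eta$, the primitive vector $\eta e_1$ is parallel to none of the differences $h_i-h_j$ with $i\neq j$. The vectors $\eta^{-1}h_i$ therefore have distinct second coordinates. By~\eqref{eq:word}, the factors $c(\eta,\cdot)$ are constant on $\mathcal T_{A,b}$. We apply~\eqref{eq:equiv}, and then Lemma~\ref{lem:thin} to the functions $\alpha_i^\eta$ and the shifts $\eta^{-1}h_i$. This gives
$$\Big|\int_{\eta\mathcal T_{A,b}}\psi\Big|\ll_k\Big(\frac{WJ^2}A+J^{-2^{1-k}}\Big)\,|\eta\mathcal T_{A,b}|.$$

For an interval $I$, let $\Delta(I,y_0)=\{(x,y):0<y\leq y_0,\ x/y\in I\}$. With $b=y_0/q_n$, we have
$$\Delta(I,y_0)\subset\eta\mathcal T_{A,b}\subset\Delta\big(I,(1+1/A)y_0\big).$$
Summing over the intervals $I$ contained in a given bounded interval $I_0$, we get
$$\int_{\Delta(I_0,y_0)}\psi\ll_{k,I_0,y_0}\frac{WJ^2}A+J^{-2^{1-k}}.$$
Let $A\to\infty$ and then $J\to\infty$. The integral vanishes for all $I_0$ and $y_0$, so $\psi=0$. This proves the theorem when $\beta=1$.

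\subsection{The weight}

Fix an integer $n_1>\max|h_i-h_j|$. By the hypothesis on $\beta$, for each fixed $J$ we have
$$\sum_{v\in Q\Omega}\beta(v)F(v)=\sum_{v\in Q\Omega}\beta(v)\,\E_{l\leq J}F(v+ln_1e_1)+o(Q^2).$$
We apply the Cauchy--Schwarz inequality and expand the square. The terms with $l\neq l'$ are correlations with $2k$ distinct shifts and a balanced factor, so they are $o(Q^2)$ by the case just proved. Our sum is thus $O(Q^2J^{-1/2})+o(Q^2)$, and we let $J\to\infty$.\qed

\section{Applications}

In the first three proofs we take $\Omega=\{0<x\leq y\leq1\}$. Any function of $q$ alone, bounded by $1$, is an allowed weight $\beta$. Choosing it to be a suitable sign produces the absolute values in the statements. We also recall that only $O(Q^2/d_0)$ non-zero vectors of size $O(Q)$ have gcd larger than $d_0$. Theorem~\ref{th:main} may therefore be summed over all values of the gcds.

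\subsection{Orbits and modular symbols}

\begin{proof}[Proof of Theorem~\ref{th:orbits}]
Let $\Gamma'$ be the normal core of $\Gamma$. The function $\alpha_i=\1_{\cO_i}$ is admissible for $\Gamma'$, with $t=0$ and with $\Phi_i$ the indicator function of a union of circles. By Lemma~\ref{lem:mean}, $\fd(\cO_i)=d_i^{-2}\zeta(2)^{-1}\int\Phi_i$, and similarly for $\overline\cO_i$.

The operation $\sharp$ commutes with $SL(2,\Z)$, so $\Phi_i^\sharp$ is invariant under $\Gamma\,\overline{\Gamma'}=\overline\Gamma$. It is supported on the circles of $\overline\cO_i$ and has the same integral as $\Phi_i$. Hence
$$\alpha_i^\sharp=\frac{\fd(\cO_i)}{\fd(\overline\cO_i)}\,\1_{\overline\cO_i},$$
and Theorem~\ref{th:main} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:symbols}]
By~\cite[Proposition~1.4]{Manin}, the map $\gamma\mapsto\{0,\gamma0\}$ is a surjective homomorphism $\Gamma_0(M)\to H$, trivial on $-I$ and on parabolic elements. Let $\Gamma$ be the kernel of its reduction modulo $m$.

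The group $\overline\Gamma$ contains $-I$ and all conjugates of $T^M$, so it contains $\Gamma(M)$ by Wohlfahrt's theorem~\cite{Wohlfahrt}. It also contains $T$. Thus $\Gamma_0(M)/\overline\Gamma$ is a quotient of both $(\Z/M\Z)^\times$ and $H/mH$, and is trivial.

The $\Gamma_0(M)$-orbit of $(0,1)$ consists of the primitive $(a,q)$ with $q$ prime to $M$. It splits into $|H/mH|$ orbits of $\Gamma$, which are the level sets of $\{0,a/q\}$ modulo $m$. These are permuted transitively by $\Gamma_0(M)$, so they have equal densities. We conclude by Theorem~\ref{th:orbits}.
\end{proof}

\subsection{The Euclidean algorithm}

From now on $\Gamma=SL(2,\Z)$, so that $\cC=\R/\Z$. Let $a/q=[a_0;a_1,\dots,a_r]$ be reduced, with $q>2$. We recall that
\begin{equation}\label{eq:reverse}
\frac{\overline a}q\equiv(-1)^{r-1}x^*\pmod1,\qquad x^*=\frac{q_{r-1}}q=[0;a_r,\dots,a_1]<\frac12.
\end{equation}
By~\eqref{eq:theta}, $\theta(v)$ is within $1/(2q^2)$ of $\overline a/q$.

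\begin{proof}[Proof of Theorem~\ref{th:length}]
By orthogonality, we have to bound the weighted sums of $\prod_i\e(t_i\ell(x_i))$, where $t_i\in\frac1m\Z\cap[0,1)$ and some $t_i$ is non-zero. Fix the gcds of the vectors $v+h_i$. A factor with $t_i=0$ is admissible, and a factor with $2t_i\notin\Z$ is balanced.

By~\eqref{eq:reverse}, for $q>2$ the sign $(-1)^{\ell(v)}$ equals $-1$ if $\theta(v)\in(0,\frac12)$, and $1$ otherwise. This step function has mean zero, so a factor with $t_i=\frac12$ also agrees with a balanced function outside a negligible set. Theorem~\ref{th:main} now applies.
\end{proof}

\subsection{Joint limit laws}

\begin{proof}[Proof of Theorem~\ref{th:laws}]
We cut the sum in the middle, as is done in~\cite{KL}. For $x\in\R/\Z$, let
$$S_L(x)=\sum_{j\geq1,\ q_j(x)\leq L}\epsilon^{j-1}f(a_j(x)).$$
This is a step function whose $O(L^2)$ jumps are at rationals of denominator at most $2L$. In particular, $S_L(\overline a/q)=S_L(\theta(v))$ for $q>2L$.

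We claim that there is a choice of $L=o(\sqrt Q)$ for which
\begin{equation}\label{eq:halves}
S(a/q)=S_L(a/q)+S_L(\overline a/q)+o(B_Q)
\end{equation}
in probability, over the reduced fractions modulo $1$ with $q\leq2Q$.

First take $L=\sqrt Q/K$ with $K$ fixed, and discard the proportion $O(K^{-4})$ of fractions with $q\leq2L^2$. Let $q_j^*$ be the continuant of $(a_j,\dots,a_r)$, so that $q_{j-1}q_j^*\leq q\leq2q_{j-1}q_j^*$. We use~\eqref{eq:reverse} and the identity $1-x^*=[0;1,a_r-1,a_{r-1},\dots,a_1]$. They show that $S_L(\overline a/q)$ is the sum of the terms of $S(a/q)$ with $q_j^*\leq L$, up to an error bounded in terms of $a_r$. No such term has $q_j\leq L$.

The terms counted in neither half have $q_j>L$ and $q_{j-1}<2K\sqrt Q$, so there are $O_K(1)$ of them. If one of them has $a_j>C$, then $n=q_{j-1}$ satisfies $\dist(na/q,\Z)\leq\min(1/(Cn),1/L)$. Summing over $n$ and $q$, we see that this has probability $O(C^{-1}\log(2KC))+o(1)$. Moreover, $a_r>C$ has probability $O(1/C)$. For fixed $K$, the error term in~\eqref{eq:halves} is thus bounded in probability outside the discarded set. Since $B_Q\to\infty$, the claim follows on letting $K\to\infty$ slowly enough.

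For $\xi\in\R$, put
$$\Phi_\xi=\exp\Big(i\xi\,\frac{S_L-A_Q/2}{B_Q}\Big),\qquad\phi_Q(\xi)=\int_0^1\Phi_\xi(x)\df x.$$
The function $\Phi_\xi$ has $o(Q)$ jumps. Hence $\Var(\Phi_\xi)=o(Q)$, and $\beta(v)=\Phi_\xi(a/q)$ is an allowed weight, whose mean over all pairs is $\phi_Q(\xi)+o(1)$. For the same reason, $S_L(x_i)=S_L(a/q)$ with probability $1-o(1)$. By~\eqref{eq:halves} and Theorem~\ref{th:main}, summed over the gcds,
\begin{equation}\label{eq:joint}
\E_{0<a\leq q\leq Q}\exp\Big(i\sum_{j=1}^k\xi_j\frac{S(x_j)-A_Q}{B_Q}\Big)=\phi_Q(\xi_1+\dots+\xi_k)\prod_{j=1}^k\phi_Q(\xi_j)+o(1).
\end{equation}

It remains to identify the limit of $\phi_Q$. We use Theorem~\ref{th:main} with $k=1$ and $d=1$. Over reduced fractions, the mean of $\Phi_\xi(\overline a/q)$ is $\phi_Q(\xi)+o(1)$. So is the mean of $\Phi_\xi(a/q)$, because $a\mapsto\overline a$ is a permutation. The mean of their product is then $\phi_Q(\xi)^2+o(1)$. By~\eqref{eq:halves} and the hypothesis, $\phi_Q^2$ tends to the characteristic function $\widehat\nu$.

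Let $Y,Y'$ be independent, with characteristic function $\phi_Q$. Since $\mathbb P(\pm Y>C)^2\leq\mathbb P(\pm(Y+Y')>2C)$, the laws of $Y$ are tight. Any limit law has a characteristic function whose square is $\widehat\nu$. As $\widehat\nu$ does not vanish, there is only one such function. Hence $\phi_Q$ converges to it, and~\eqref{eq:joint} completes the proof.
\end{proof}

\end{document}
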